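\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand\sO{\mathcal O}
\newcommand\sH{\mathcal H}
\newcommand\sM{\mathcal M}
\newcommand\sP{\mathcal P}
\newcommand\sE{\mathcal E}
\newcommand\qq{\mathbb Q}
\newcommand\zz{\mathbb Z}
\newcommand\rr{\mathbb R}
\newcommand\cc{\mathbb C}
\newcommand\pp{\mathbb P}
\newcommand\hh{\mathbb H}
\newcommand\mb{\mathbf M_{\textup B}}
\newcommand\mk{\mathbf M_{\textup K}}
\DeclareMathOperator{\homo}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Fil}{Fil}

\title{Picard jump loci of quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

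\begin{document}

\begin{abstract}
We show that the multiplicity of a character in the N\'eron--Severi group of a Kummer cover of a smooth complex quasi-projective variety is governed by finitely many torsion translates of subtori. The dimension, the number of radicals and the order of the character are arbitrary. In particular, the Picard numbers of the congruence covers of a hypersurface complement are polynomial periodic. The proof uses the $p$-adic continuity of crystalline Frobenius in the exponents, the geometry of numbers, and the structure of cohomology jump loci.
\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a smooth connected quasi-projective variety over $\cc$, and put $\mb(U)=\homo(\pi_1(U),\cc^*)$. Write $\NS(U)\subset H^2(U,\cc)$ for the span of the classes of divisors. A torsion point $\chi\in\mb(U)$ becomes trivial on a finite abelian cover $U'$, and $H^2(U,L_\chi)$ is an eigenspace of $H^2(U',\cc)$. Set
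$$N(U,\chi)=\NS(U')\cap H^2(U,L_\chi),\qquad \rho(\chi)=\dim N(U,\chi).$$
These do not depend on $U'$. We call the level sets of $\rho$ the {\it Picard jump loci} of $U$.

A {\it torsion coset} is a translate of a subtorus by a torsion point. By Simpson \cite{s2} and Budur--Wang \cite{bw}, the function $\dim H^i(U,L_\chi)$ jumps along finitely many torsion cosets. This describes the Betti numbers of all abelian covers of $U$. We prove the corresponding statement for divisor classes on Kummer covers.

Let $\mk(U)\subset\mb(U)$ be the subtorus formed by the monodromies of the functions $t_1^{s_1}\cdots t_r^{s_r}$, where $t_i\in\sO(U)^*$ and $s_i\in\cc$. If a smooth compactification $\bar U$ has $b_1(\bar U)=0$, then $\mk(U)$ is the identity component of $\mb(U)$.

\begin{theorem}\label{main}
Let $Z$ be a translate of $\mk(U)$ by a torsion point. There are torsion cosets $Z_1,\dots,Z_l\subset Z$ and integers $c_1,\dots,c_l$ such that
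$$\rho(\chi)=\sum_{i\,:\,\chi\in Z_i}c_i$$
for every torsion point $\chi\in Z$.
\end{theorem}

The number of $n$-torsion points on a torsion coset of dimension $e$ is $n^e$ or $0$, according as $n$ is or is not divisible by a certain integer. Summing over characters gives the following.

\begin{cor}
Suppose $b_1(\bar U)=0$, as holds for every open subset of $\pp^d$. Let $U_n\to U$ be the cover with group $H_1(U,\zz/n)$. Then $\dim\NS(U_n)$ is a polynomial in $n$ with periodic coefficients.
\end{cor}

Unlike $\dim H^i$, the function $\rho$ is defined only at torsion points and has no evident semicontinuity. One has to show that sporadic divisor classes cannot occur for a Zariski dense set of characters. This is done by the next statement, a Noether--Lefschetz theorem with no genericity assumption on the surface.

\begin{theorem}\label{surf}
Let $S$ be a smooth connected quasi-projective surface. Let $t=(t_1,\dots,t_r)$, $r\geq1$, be units on $S$ that are multiplicatively independent modulo constants. There is a finite union $B\subset S$ of curves contracted by $t$ such that
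$$N(S,\chi)=\ker\big(H^2(S,L_\chi)\to H^2(S-B,L_\chi)\big)$$
for all torsion characters $\chi$ pulled back by $t$, outside finitely many proper torsion cosets. In particular, if $t$ has finite fibers, then $N(S,\chi)=0$ for these $\chi$.
\end{theorem}

The complement of four general lines in $\pp^2$ gives the Fermat surfaces, for which Aoki and Shioda \cite{ao,as} found the cosets explicitly. Polynomial periodicity of Betti numbers goes back to Sarnak and Adams \cite{sa}. For characters pulled back from a curve, the Shioda--Tate formula turns our problem into that of bounding Mordell--Weil ranks in abelian towers. That problem was studied by Fastenberg, Silverman and Ellenberg \cite{f,sil,e}, among others. The closest earlier work is the recent preprint \cite{mw} on Mordell--Weil groups over unramified abelian extensions. It shows in particular that the points of an abelian variety over $\cc(t)$ in the Kummer tower are defined at a finite level. We claim no novelty for characters pulled back from a curve, and we do not use \cite{mw}. In general the covers of the fibers vary together with the cover of the base, so there is no fixed abelian variety to work with.

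Theorem \ref{main} does not treat families of characters transverse to $\mk(U)$. In particular it says nothing about \'etale covers of projective varieties. Our proof is not effective.

We use two known principles. First, divisor classes span a subspace of the Hodge filtration that is stable under crystalline Frobenius \cite{bo}. Costa and Sert\"oz \cite{cs} use this to bound individual Picard numbers. Second, Frobenius on cohomology twisted by $t^s$ is $p$-adically continuous in $s$. This is Dwork's Boyarsky principle \cite{dw}. The Hodge filtration, however, depends on the {\it real} position of $s$. Galois conjugation lets us move $s$ in certain real directions while keeping it almost fixed $p$-adically, and so impose more and more conditions on a divisor class. The prime $p$ must not divide the order of the character, so it cannot be fixed in advance. For this reason only some real directions are available, which is the main difficulty.

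Section 2 studies the Hodge filtration along a real direction, and Section 3 contains the $p$-adic argument. Section 4 treats products of curves. In Section 5 we show, using cohomology jump loci, that one direction suffices unless the classes come from a product of curves.

\section{The Hodge filtration along lines}

Let $X$ be smooth projective of dimension $d\in\{1,2\}$, let $D=\sum D_\alpha$ be a simple normal crossing divisor, and let $U=X-D$. Let $\Gamma$ be a lattice with a homomorphism $\Gamma\to\sO(U)^*$, $m\mapsto t^m$. Equivalently, we are given a map $t:U\to T=\homo(\Gamma,\cc^*)$. We assume that each linear form $\ell_\alpha(m)=\operatorname{ord}_{D_\alpha}t^m$ is nonzero.

For a divisor $E=\sum E_\alpha D_\alpha$ and $s\in\Gamma_\cc$, put
$$C(s,E)=\big(\Omega^\bullet_X(\log D)(E),\ d+s\cdot d\log t\big).$$
Multiplication by $t^m$ identifies $C(s,E)$ with $C(s-m,E-\operatorname{div}t^m)$. We call this {\it translation} by $m$. Over any base ring, the residue homotopy \cite[\S2]{ev} shows that
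\begin{equation}\label{qis}
C(s,E-D_\alpha)\to C(s,E)\ \text{ is a quasi-isomorphism if $\ell_\alpha(s)-E_\alpha$ is invertible.}
\end{equation}
So if no $\ell_\alpha(s)$ is an integer, all these complexes compute $H^*(U,L_s)$, where $L_s$ is the local system of $d+s\cdot d\log t$. Over the function field of $\Gamma_\cc$ they have a common cohomology group $\sH$ in degree $d$. Translations act semilinearly on $\sH$.

The hyperplanes $\ell_\alpha\in\zz$ in $\Gamma_\rr$ are the {\it walls}, and the components of their complement are the {\it chambers}. For $x\in\Gamma_\rr$ put $E(x)=\sum\lfloor\ell_\alpha(x)\rfloor D_\alpha$. The {\it test} at $x$ is the natural map
$$\lambda_x:\hh^d(X,C(s,E(x)))\to H^d(X,\sO(E(x))).$$
If $a\in\Gamma_\qq$ is off the walls, then $H^d(U,L_a)$ is pure, and at $s=a$ the kernel of $\lambda_a$ is the step $\Fil^1$ of its Hodge filtration. For $\Sigma\subset\Gamma_\rr$, let $K(\Sigma)\subset\sH$ be the common kernel of the tests at the points of $\Sigma$ off the walls. The goal of this section is to control $K(\Sigma)$ when $\Sigma$ is a line.

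\begin{lemma}\label{hull}
Let $0\neq e\in\Gamma_\rr$, and let $\langle e\rangle$ be the smallest rational subspace containing $e$. Then $K(x+\rr e)=K(x+\langle e\rangle)$ for all $x$.
\end{lemma}
\begin{proof}
For $y\in x+\langle e\rangle$ put $K_y=K(y+\rr e)$. Finitely many chambers suffice to cut out $K_y$, and nearby lines meet them. So $K_{y'}\subset K_y$ for $y'$ near $y$. The set where $\dim K_y$ is minimal is therefore open. It is invariant under the dense subgroup $\rr e+(\Gamma\cap\langle e\rangle)$ of $\langle e\rangle$, so it is everything. Hence $K_y$ is locally constant, and thus constant.
\end{proof}

We recall some facts from \cite{gl,ls}. If $P$ is a perverse sheaf on $T$, then $H^i(T,P\otimes L_\chi)=0$ for $i\neq0$ and $\chi$ in a dense Zariski open set. The generic fiber $\sM(P)$ of the de Rham family $s\mapsto H^0(T,P\otimes L_s)$ is the {\it Mellin transform} of $P$. It is a difference module, that is, a vector space over $\cc(s)$ with a semilinear action of $\Gamma$. If $P$ is simple, then $\sM(P)$ is simple or zero, and in the first case it determines $P$. In the second case $P$ is called {\it negligible}. On $\cc^*$ the negligible simple objects are the shifted rank one local systems.

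\begin{lemma}\label{pos}
Let $a\in\Gamma_\qq$ be off the walls. Let $w\in\Gamma$, and suppose that $f=t^w$ extends to a nonconstant morphism $X\to\pp^1$. Put $Q={}^pH^0(Rf_*L_a[d])$, so that $\sM(Q)$ is the cohomology at the generic point of the line $a+\cc w$. If $d=1$, let $Q'=Q$. If $d=2$, let $Q'$ be the sum of the constituents $\IC(W)$ of $Q$ for which $W$ is a non-unitary local system on an open subset of $\cc^*$. Then the tests at the points of $a+\rr w$ are jointly injective on $\sM(Q')$.
\end{lemma}
\begin{proof}
The extension of $L_a$ across $D$ is clean, so $Q$ is pure and semisimple. Write $Q'=\bigoplus\IC(W)\otimes G_W$ with the $W$ irreducible and distinct. The common kernel of the tests is stable under translation by $w$. Hence it equals $\bigoplus\sM(\IC(W))\otimes G'_W$ for some subspaces $G'_W\subset G_W$.

Fix a non-negligible $W$. The summand $W\otimes G_W$ of $R^{d-1}f_*L_a$ is the tensor product of a polarizable complex variation of Hodge structure on $W$ and a complex Hodge structure on $G_W$. If $d=2$, then $W$ has two Hodge types, since it is not unitary. So for both values of $d$ we may take $G_W$ of type $(0,0)$, and then $W/\Fil^1\neq0$.

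For $\sigma\in\qq$, twist $W$ by the $\sigma$-th power of the coordinate and take the canonical extension with residues in $[0,1)$. Let $\sE_\sigma$ be its quotient by $\Fil^1$. By \cite{z}, outside finitely many classes $\sigma\bmod\zz$, the test at $s=x=a+\sigma w$ maps the $W$-part onto $H^1(\pp^1,\sE_\sigma)\otimes G_W$, acting as the identity on $G_W$. It suffices to show that $H^1(\pp^1,\sE_\sigma)\neq0$ for all rational $\sigma$ in an interval.

The degree of $\sE_\sigma$ is its parabolic degree $\mu$, which is independent of $\sigma$, minus the sum of its parabolic weights. Each weight at $0$ or $\infty$ has average $1/2$ over $\sigma\in[0,1]$. Thus the average of $-\deg\sE_\sigma-\operatorname{rk}\sE_\sigma$ is $-\mu$ plus the sum of the weights at points of $\cc^*$. If $d=2$, then $\mu<0$ by stability \cite{s1}, since $\sE_\sigma$ is a proper Higgs subbundle. If $d=1$, then $\mu=0$, and $W$ has finite monodromy and is ramified at a point of $\cc^*$. In both cases the average is positive, and Riemann--Roch concludes the proof.
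\end{proof}

\begin{cor}\label{curve}
Suppose $X$ is a curve and some $\ell_\alpha(e)$ is nonzero. Then $K(x+\rr e)=0$ for every rational $x$ off the walls, and for almost every $x\in\Gamma_\rr$.
\end{cor}
\begin{proof}
Choose $w\in\Gamma\cap\langle e\rangle$ with $t^w$ nonconstant. By Lemma \ref{hull} it suffices to treat $e=w$. For rational $x$, use Lemma \ref{pos} and the openness of injectivity. Outside a locally finite union of hyperplanes, the set of chambers met by $x+\rr w$ is locally constant in $x$. This gives the second assertion.
\end{proof}

We also need some projectors. Suppose $d=2$ and $t$ is proper. Put $M={}^pH^0(Rt_*\cc[2])$. By the decomposition theorem and generic vanishing, for $\chi$ in a dense Zariski open set we have
$$H^2(U,L_\chi)=H^0(T,M\otimes L_\chi)=\bigoplus_PV_P(\chi).$$
Here $P$ runs through the simple constituents of $M$, and $V_P$ comes from the $P$-isotypic part. The isotypic projectors are central in $\End(M)$ and defined over a number field $\Phi$. The center of $\End(M)$ has Hodge type $(0,0)$, since a connected group acts trivially on a commutative semisimple algebra. So the projectors are $\Phi$-linear combinations of morphisms of Hodge modules \cite{sai}. By the Lefschetz theorem on $(1,1)$-classes, for torsion $\chi$ in the open set,
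\begin{equation}\label{split}
N(U,\chi)=\bigoplus_P N(U,\chi)\cap V_P(\chi).
\end{equation}
Lift the projector for $P$ to an idempotent of the direct image $\mathcal D$-module complex $t_+\sO_U$. By \eqref{qis} it induces an idempotent $\pi_P$ of $\sH$. This idempotent commutes with translations, has poles only along hyperplanes $\ell_\alpha(s)\in\zz$, and specializes to the projector onto $V_P(\chi)$.

\section{Torsion points and Frobenius}

We keep the notation of Section 2, allowing $X$ to be disconnected. Let $\pi$ be the identity or one of the $\pi_P$. The goal of this section is Proposition \ref{key}.

A sequence $a_k\in\Gamma_\qq$ is {\it strict} if each nonzero $h\in\Gamma^\vee$ satisfies $h(a_k)\in\zz$ for only finitely many $k$. We fix a strict sequence. We usually drop the index $k$, take $k$ large, and pass to subsequences freely. Let $n$ be the order of $a$ modulo $\Gamma$. A quantity is {\it small} if it is at most $(\log n)^C$ with $C$ independent of $k$.

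Fix an integer $M_0\geq1$. A {\it conjugate} is a point $b\in\Gamma_\qq$ with $b\equiv ua\bmod\Gamma$, where $u$ is prime to $n$ and $u\equiv1\bmod M_0$. By Weyl's criterion and the usual bound for Gauss sums, the conjugates become equidistributed in $\Gamma_\rr/\Gamma$. By Laurent's theorem \cite{la}, their characters eventually lie in any given dense Zariski open subset of the character torus of $T$.

\begin{lemma}\label{fast}
After passing to a subsequence, there are nonzero rational subspaces $F=F_k\subset\Gamma_\rr$ such that:
\begin{enumerate}
\item $F$ is the common kernel of some $h_1,\dots,h_i\in\Gamma^\vee$ of small length with $h_j(a)\in\zz$;
\item $(\Gamma+\zz a)\cap F$ has a basis whose lengths are $O((\log n)^{-C})$ for every $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lattice $\Lambda=\{h\in\Gamma^\vee:h(a)\in\zz\}$ has index $n$. So its successive minima $\mu_1\leq\dots\leq\mu_r$ satisfy $\mu_r\gg n^{1/r}$. We may assume that $\log\mu_j/\log\log n$ is bounded for $j\leq i$ and tends to infinity for $j>i$, where $0\leq i<r$. Let $h_1,\dots,h_i$ realize the first $i$ minima, and let $F$ be their common kernel. The image of $\Lambda$ in $F^\vee$ has first minimum at least $\mu_{i+1}-\sum_{j\leq i}\mu_j$. Its dual lattice is $(\Gamma+\zz a)\cap F$, so (2) follows from the transference theorem.
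\end{proof}

The same $F$ works for all $ua$ with $u$ prime to $n$. By (1), $\Gamma\cap F$ has a basis of small length.

\begin{lemma}\label{unit}
Let $b$ be a conjugate in a fixed bounded set. Consider a small number of integer polynomials on $\Gamma$, of bounded degree and with small coefficients, none vanishing identically on $b+F$. For $C$ large there is a rational point $s_b\in b+F$ such that, for every prime $p\geq(\log n)^C$, the point $s_b$ is $p$-integral and the polynomials take $p$-adic unit values at it.
\end{lemma}
\begin{proof}
The space $b+F$ is defined by linear equations with small integer coefficients. So it contains a point with small numerators and denominator. Add a small integer combination of a basis of $\Gamma\cap F$ to avoid the zeros of the product of the polynomials. Each value is then a nonzero fraction with small numerator and denominator.
\end{proof}

\subsection*{Clusters and detectors}
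Suppose $K(x_0+\rr e)\cap\pi\sH=0$. Finitely many tests suffice for this. So there are real numbers $\tau_1,\dots,\tau_h$, a ball $\Omega\ni x_0$, a number $\delta>0$ and a polynomial $\Delta\neq0$ with the following properties.
\begin{itemize}
\item For $x\in\Omega$ and $e'$ near $e$, the points $y_i=x+\tau_ie'$ lie in fixed chambers, at distance more than $\delta$ from the walls.
\item Where $\Delta(s)\neq0$, the inclusions $C(s,\min_lE(y_l))\to C(s,E(y_i))$ are quasi-isomorphisms, and all cohomology groups are locally free. Moreover $\pi$ is regular, and the $\lambda_{y_i}$ together with $1-\pi$ are jointly injective on each fiber.
\end{itemize}
We call these data a {\it cluster} in the direction $e$. Each of our arguments uses finitely many clusters. Spread them out, with $X$, $D$ and $t$, over a finitely generated ring $R\subset\cc$ smooth over $\zz$. We take $R$ to contain the $M_0$-th roots of unity, $1/M_0$, and generators of $\Phi$.

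Choose a point of $R$ with values in a number field, at which the polynomials $\Delta$ remain nonzero. Let $\sP$ be the set of large primes that split completely in this field. For $p\in\sP$ we get a map $R\to\mathbb F_p$. Lifting \'etale coordinates to algebraically independent $p$-adic integers, we lift it to an {\it embedding} $R\to\zz_p$. Replace each $\Delta$ by an integer multiple of the norm of its specialization. Then $\Delta$ has integer coefficients, and the second property holds on every residue class $s\bmod p$ where $\Delta(s)\not\equiv0$. After removing a set of arbitrarily small measure, we may assume that $\Omega$ is a finite union of balls on which $\Delta$ does not vanish.

For a large constant $C$, choose $p\in\sP$ with
$$p\nmid n,\qquad(\log n)^C\leq p\leq2(\log n)^C.$$
This is possible because $\sP$ has positive density and $n$ has $O(\log n)$ prime factors. Note that $p\equiv1\bmod M_0$. We now work over $\zz_p$, and put
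$$H(s,x)=\hh^d(X,C(s,E(x)))\qquad(s\in\Gamma\otimes\zz_p,\ x\in\Gamma_\rr).$$

A {\it detector} for a conjugate $b$ consists of a $p$-integral rational point $s_b\in b+F$ and finitely many points $y_i\in b+F$, subject to two conditions. The $y_i$ must lie within $\sqrt p$ of $b$ and at distance more than $\delta$ from the walls. The conclusions of the second property of a cluster must hold on the residue class of $s_b$ modulo $p$. By translation, the existence of a detector depends only on $b\bmod\Gamma$.

\begin{lemma}\label{det}
Suppose that unit vectors $e_k\in F_k$ converge to $e$, and that $K(x_0+\rr e)\cap\pi\sH=0$ for some $x_0$. Then the proportion of conjugates having a detector is bounded away from zero.
\end{lemma}
\begin{proof}
Take a cluster in the direction $e$. For a conjugate $b\in\Omega$ put $y_i=b+\tau_ie_k$. Since $\Delta(b)\neq0$, Lemma \ref{unit} provides $s_b$. Now use equidistribution.
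\end{proof}

\subsection*{Frobenius}
The connection $(\sO(E),d+s\cdot d\log t)$ is a logarithmic crystal on the reduction of $(X,D)$; see \cite{k1}. A local logarithmic lift of Frobenius sends $t$ to $t^pv$ with $v\equiv1\bmod p$. Multiplication by $v^s$ identifies the pullback of this connection with $(\sO(pE),d+ps\cdot d\log t)$. These identifications are compatible with the Taylor isomorphisms between different lifts. We obtain maps
$$R\Gamma(X,C(s,E))\to R\Gamma(X,C(p^js,p^jE))$$
compatible with translations. Since $p^jE(x)\leq E(p^jx)$, they induce
$$\varphi^j:H(s,x)\to H(p^js,p^jx).$$
We need three properties of these maps.

(F1) {\it Modulo $p^\nu$, the complexes and the maps between them depend on $s$ only through $s\bmod p^\nu$.} Indeed, $v^{p^\nu}\equiv1\bmod p^\nu$.

For the other two, let $p\nmid n'$, and let $Y$ be a toroidal resolution of the normalization of $X$ in the $n'$-th roots of the $t^m$. It is smooth and projective over $\zz_p$ and logarithmically \'etale over $X$. The resolution has no higher direct images of $\sO_Y$; see \cite{k2}. Hence the logarithmic de Rham cohomology of $Y$ in degree $d$ is $\bigoplus H(b,b)$, summed over $b\in\frac1{n'}\Gamma/\Gamma$, and $\varphi$ is its crystalline Frobenius.

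(F2) {\it Suppose $x$ and $p^jx$ are off the walls, and the cohomology at both ends is locally free on the residue classes of $s$ and $p^js$. Then $\varphi^j$ raises the valuation of a vector by at most $2j$.} On the cohomology of $Y$ there is a map whose composite with $\varphi$ is $p^d$ \cite[2.24]{hk}. This proves the claim when $s=x$ is rational and $p$-integral. Such points are dense in $(\Gamma\otimes\zz_p)\times\Gamma_\rr$, so (F1) gives the general case.

(F3) {\it Let $d=2$. For a conjugate $b$, let $N_\pi(b)\subset H(b,b)\otimes\qq_p$ be the part of the span of the divisor classes that lies in the image of $\pi$. Then $\lambda_b$ kills $N_\pi(b)$, and $\varphi N_\pi(b)\subset N_\pi(pb)$.} Since $Y$ has good reduction, inertia acts trivially on its geometric N\'eron--Severi group modulo torsion. So the divisor classes are spanned by Chern classes defined over unramified extensions. These lie in $\Fil^1$, and the semilinear Frobenius multiplies them by $p$ \cite[\S3]{bo}. By \eqref{split}, the sum of the $N_\pi(ua)$ over all $u$ prime to $n$ is spanned by $\Phi$-linear combinations of such classes. As $\Phi\subset\qq_p$, it is stable under Frobenius.

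Because $R\to\zz_p$ is injective, $N_\pi(b)$ has the same dimension and position as its counterpart over $\cc$.

The auxiliary spaces in the next statement are needed only in Case 3 of Section 4.

\begin{prop}\label{key}
Suppose that the proportion of conjugates having a detector is bounded away from zero. For each conjugate $b$, let $G_b$ be a $\qq_p$-vector space of bounded dimension, with subspaces $A_{b,j}\subset G_b^\vee$ for $j\geq0$. Then there are conjugates $b$ and $b'\in b+F$, and an index $j_*$, with the following property. If an element of $H(b',b')\otimes G_b$ is killed by
$$(\lambda_{p^jb'}\varphi^j)\otimes u\quad\text{and}\quad((1-\pi)\varphi^j)\otimes u\qquad\text{for all }j\geq0,\ u\in A_{b,j},$$
then it is killed by $1\otimes u$ for all $u\in A_{b,j_*}$.
\end{prop}
\begin{proof}
Fix $q>\dim\sH\cdot\max_b\dim G_b$. Multiplication by $p$ permutes the conjugates modulo $\Gamma$. By averaging, there are a conjugate $b$ and even integers $0=j_0<j_1<\dots<j_q\leq J$ such that every $p^{j_i}b$ has a detector. Here $J$ is independent of $k$. Put $s=s_b$. Let $\mathbb B\subset b+F$ be the ball of radius $\delta$ about one of the points $y_i$ of the detector of $b$. The free module $H=H(s,x)$ is the same for all $x\in\mathbb B$.

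{\it Step 1: a multilinear form.} Choose $I\subset\{j_1,\dots,j_q\}$ of maximal size, and $u_j\in A_{b,j}$ for $j\in I$, such that the forms $f_j\otimes u_j$ are linearly independent for some $f_j\in H^\vee$. Since $|I|<q$, some $j_*\in\{j_1,\dots,j_q\}$ is not in $I$. By maximality, whenever the $f_j\otimes u_j$ are independent, their span contains $H^\vee\otimes A_{b,j_*}$.

A suitable maximal minor of the $f_j\otimes u_j$ is a nonzero multilinear form in the $f_j$. Scale it to a primitive tensor $\Theta\in H^{\otimes I}$. Thus the $f_j\otimes u_j$ are independent whenever $\Theta((f_j))\neq0$.

{\it Step 2: the real position.} We go through $j\in I$ in increasing order, shrinking $\mathbb B$ to radius $\delta p^{-j}$ at stage $j$. At the start of that stage, $p^j\mathbb B$ is a ball of radius at least $\delta p^2$ in $p^jb+F$. Let $(s',\{y_i\})$ be the detector of $p^jb$. We have $p^js-s'\in(\Gamma\cap F)\otimes\zz_p$. Choose $m\in\Gamma\cap F$ congruent to it modulo $p$, with $p^jb+m$ within $p^{3/2}$ of the center of $p^j\mathbb B$. This is possible because $\Gamma\cap F$ has a basis of small length.

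Now $p^j\mathbb B$ contains the $\delta$-ball about each $y_i+m$. By translation and the definition of a detector, the modules $H(p^js,y_i+m)$ are identified with one another. The maps $\varphi^j$ from $H$ are compatible with these identifications, since they all factor through $C(p^js,p^jE(x))$. The tests and $1-\pi$ are jointly injective modulo $p$. Hence, by (F2), for each primitive $v\in H$ there are an index $i$ and a coordinate $f_j$ of $(\lambda_{y_i+m},1-\pi)\circ\varphi^j$ such that $f_j(v)$ has valuation at most $2J$.

Consider $\Theta$ contracted with the forms chosen at the earlier stages. View it as a matrix with columns in the $j$-th factor $H$, and let $v$ be a column of least valuation, divided by a power of $p$ to make it primitive. Choose $i$ and $f_j$ for this $v$. Replace $\mathbb B$ by the ball of radius $\delta p^{-j}$ about $p^{-j}(y_i+m)$.

After the last stage, $\Theta((f_j))$ has valuation less than $\nu=2Jq+1$, and $\mathbb B$ has radius at least $\delta p^{-J}$.

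{\it Step 3: an actual conjugate.} Let $\epsilon_1,\epsilon_2,\dots$ be the basis in Lemma \ref{fast}(2), and write $\epsilon_l\equiv\kappa_lb\bmod\Gamma$ with $\kappa_l\in\zz$. We look for
$$b'=b+M_0\sum_lc_l\epsilon_l\qquad(c_l\in\zz)$$
with $b'\in\mathbb B$ and $b'\equiv s\bmod p^\nu$. Since $p\nmid nM_0$, the congruence prescribes each $c_l$ modulo $p^\nu$. The condition $b'\in\mathbb B$ holds when each $c_l$ lies in a certain interval, whose length eventually exceeds every fixed power of $\log n$.

By Iwaniec's bound for the Jacobsthal function \cite{i}, every interval of length $\gg(\log n)^2$ contains an integer avoiding one given class modulo each prime factor of $n$. As $p^\nu$ is small, we can choose the $c_l$ one at a time so that all partial sums of $1+M_0\sum c_l\kappa_l$ are prime to $n$. Then $b'$ is a conjugate.

By (F1), $H(b',b')$ and $H$ agree modulo $p^\nu$. So do the $f_j$ and the corresponding coordinates $f_j'$ of $(\lambda_{p^jb'},1-\pi)\circ\varphi^j$. Lift this identification to an isomorphism of free modules. Then $\Theta((f'_j))\neq0$, and Step 1 finishes the proof.
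\end{proof}

\begin{cor}\label{vanish}
Let $d=2$, and suppose that the proportion of conjugates having a detector is bounded away from zero. Then $N_\pi(b')=0$ for some conjugate $b'$.
\end{cor}
\begin{proof}
Take $G_b=\qq_p$ and $A_{b,j}=G_b^\vee$, and use (F3).
\end{proof}

\section{Products of curves}

Fix a strict sequence $a_k\in\Gamma_\qq$, subspaces $F_k$ as in Lemma \ref{fast}, unit vectors $e_k\in F_k$ converging to $e$, and a nonzero $w\in\Gamma\cap\langle e\rangle$. For a torsion character $\eta$ on a smooth curve $C$, write $IH^1(C,\eta)$ for the corresponding eigenspace in $H^1$ of the compactified cover. The main result of this section is the following.

\begin{prop}\label{prod}
Let $C_1,C_2$ be smooth connected curves, and let $q_i:\Gamma\to\sO(C_i)^*/\cc^*$ be homomorphisms with $q_1(w)\neq0$ and $q_2(w)=0$. For $b\in\Gamma_\qq$, let $N(b)$ be the part of the span of the divisor classes that lies in
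$$IH^1(C_1,L_{q_1b})\otimes IH^1(C_2,L_{q_2b}).$$
Then $N(a_k)=0$ for infinitely many $k$.
\end{prop}
\begin{proof}
Take $M_0=1$ and $\pi=1$. Divisor classes are rational, so $\dim N(b)$ is the same for all conjugates $b$. It suffices to find one with $N(b)=0$. Fill in the punctures of $C_i$ at which $q_i(\Gamma)$ has no zero or pole. Since $\ker q_1$ is rational and does not contain $w$, we have $q_1(e)\neq0$.

If $q_2\neq0$, we can use $X=\bar C_1\times\bar C_2$. Then $\sH=\sH_1\otimes\sH_2$, and each test is the tensor product of the tests on the factors. After passing to a subsequence we are in one of three cases.

{\it Case 1: $q_2(e)\neq0$.} Choose $w'\in\Gamma\cap\langle e\rangle$ with $q_2(w')\neq0$, and a rational $x$ off the walls. By Corollary \ref{curve}, the tests at some rational points $x_i\in x+\rr w'$ off the walls are jointly injective on $\sH_2$. Along $x_i+\rr w$ the test on $\sH_2$ does not change, while the tests on $\sH_1$ are jointly injective. Hence $K(x+\langle e\rangle)=0$. Now apply Lemmas \ref{hull} and \ref{det} and Corollary \ref{vanish}.

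{\it Case 2: $q_2(e)=0$ and $q_2(F_k)\neq0$.} Rescaling a basis vector of $\Gamma\cap F_k$, we find $e_k'\in F_k$ of small length such that $q_2(e'_k)$ is a unit vector. We may assume that these unit vectors converge. By Corollary \ref{curve}, $C_2$ has a cluster $(\tau_1,\dots,\tau_h;\Omega_2,\Delta_2)$ in the limit direction. Also, $C_1$ has finitely many clusters in the direction $e$ whose sets $\Omega$ cover $\Gamma_\rr/\Gamma$ up to a set of arbitrarily small measure. Call their union $\Omega_1$.

By equidistribution, a proportion of the conjugates $b$ bounded away from zero have a representative in a fixed bounded set with
$$q_2(b)\in\Omega_2,\qquad b+\tau_ie_k'-m_i\in\Omega_1\quad(1\leq i\leq h)$$
for some $m_i\in\Gamma$ of small length. Let $((\tau_{il})_l,\Delta_{1,i})$ belong to a cluster containing the $i$-th of these points, and put
$$y_{il}=b+\tau_ie'_k+\tau_{il}e_k\in b+F.$$
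Since $q_2(e_k)\to0$, the chamber of $y_{il}$ for the second factor depends only on $i$.

Apply Lemma \ref{unit} to $\Delta_2(q_2s)$, to the $\Delta_{1,i}(s-m_i)$, and to the linear forms in \eqref{qis} needed to compare the divisors $E(y_{il})$. None of them vanishes identically on $b+F$. At the resulting point $s_b$, take a nonzero vector in the tensor product modulo $p$. It survives the test on the second factor for some $i$. The result survives the test on the first factor at $y_{il}$ for some $l$. Thus $b$ has a detector, and Corollary \ref{vanish} applies.

{\it Case 3: $q_2(F_k)=0$.} Here we take $X=\bar C_1\sqcup\bar C_1$, with units $q_1$ on one copy and $-q_1$ on the other. Corollary \ref{curve} holds on both copies for almost every $x$. So by Lemma \ref{det}, Proposition \ref{key} applies to $X$. Over $\qq_p$, put
$$G_b=IH^1(C_2,L_{q_2b})\oplus IH^1(C_2,L_{-q_2b}).$$
Let $A_{b,j}$ be the annihilator of the preimage of $\Fil^1$ under the isomorphism $\varphi^j:G_b\to G_{p^jb}$. For $b'\in b+F$ we have $q_2b'=q_2b$, so $G_{b'}=G_b$.

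The space $N(b')\oplus N(-b')$ lies in $H(b',b')\otimes G_b$. As in (F3), all its images under $\varphi^j\otimes\varphi^j$ lie in $\Fil^1$. So it satisfies the hypothesis in Proposition \ref{key}. With $c=p^{j_*}b'$, we conclude that both $N(c)$ and $N(-c)$ lie in $IH^1\otimes\Fil^1$. The same holds over $\cc$, where $N(-c)$ is the complex conjugate of $N(c)$. In weight one, $\Fil^1\cap\overline{\Fil^1}=0$. Hence $N(c)=0$.
\end{proof}

\section{Kummer covers of surfaces}

Let $S$ and $t$ be as in Theorem \ref{surf}. Choose a normal crossing compactification $X$ of $S$ on which $t$ extends to a morphism to $(\pp^1)^r$. Let $U\supset S$ be the preimage of $T=(\cc^*)^r$. We are then in the situation of Section 2, with $t$ proper.

Replacing $\Gamma=\zz^r$ by a sublattice of finite index changes neither $U$ nor the characters considered. The length of $\sH$ as a difference module is at most $\dim\sH$, so we may choose the sublattice to maximize it. Then every nonzero $\sM(P)$ remains simple for all sublattices of finite index.

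Let $0\neq w\in\Gamma$ and $f=t^w$. After blowing up $X$ outside $U$, we may assume that $f$ extends to a morphism $X\to\pp^1$. Write $\operatorname{pr}:T\to\cc^*$ for the character $w$, and put
$$Q_{P,\chi}={}^pH^0\big(R\operatorname{pr}_*(P\otimes L_\chi)\big).$$
This is a direct summand of ${}^pH^0(Rf_*L_\chi[2])$. From now on, {\it generic} refers to a dense Zariski open set of characters, which we take to be defined over $\qq$.

\begin{lemma}\label{iso}
Let $P$ be a constituent of $M$ that is not supported at a point. For generic torsion $\chi$, no constituent of $Q_{P,\chi}$ is supported at a point, and all its non-negligible constituents are isomorphic.
\end{lemma}
\begin{proof}
A summand supported at $z$ gives nonzero classes in $V_P(\chi)$ supported on $f^{-1}(z)$. Such classes are combinations of components of $f^{-1}(z)$ on whose smooth locus $L_\chi$ is trivial. The fibers of $f$ have finitely many topological types as subsets of $U$. So for generic $\chi$ these components are contracted by $t$. But a class supported on fibers of $t$ has no component in $V_P$, because $P$ has no sections in degree zero supported at points. This proves the first assertion.

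For the second, we may assume $\sM(P)\neq0$. Regard it as a difference module for $\zz w$ alone. Its socle is stable under $\Gamma$, so it is semisimple. The center of its endomorphism algebra is a finite \'etale algebra over the function field of $\Gamma_\cc/\cc w$, and $\Gamma$ acts on it compatibly with translations. The branch divisor of the corresponding cover of affine space is invariant under $\Gamma$, hence empty. So the cover is trivial.

The central idempotents are fixed by a sublattice of finite index. By our choice of $\Gamma$, the only nonzero one is $1$. Thus the endomorphism algebra is central simple, and $\sM(P)$ is isotypic on a very general line $s+\cc w$. On this line it equals $\sM(Q_{P,\chi})$, where $L_\chi=L_s$. So the second assertion holds for very general $\chi$. It is a constructible condition on an algebraic family of local systems on a fixed open subset of $\cc^*$. Hence it holds for generic $\chi$.
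\end{proof}

\begin{prop}\label{punct}
Let $P$ be a constituent of $M$ that is not supported at a point. Then $N(U,\chi)\cap V_P(\chi)=0$ for all torsion $\chi$ outside finitely many proper torsion cosets.
\end{prop}
\begin{proof}
Suppose not. There are only countably many torsion cosets, so there is a strict sequence $a_k$ whose characters $\chi_k$ satisfy $N(U,\chi_k)\cap V_P(\chi_k)\neq0$. Choose $F_k$, $e_k\to e$ and $w$ as in Section 4, and put $f=t^w$. Divisor classes are rational, so the nonvanishing persists when an automorphism of $\bar\qq$ is applied to both $P$ and $\chi_k$. This does not change $F_k$.

{\it Step 1: finite monodromy.} Suppose that for some Galois conjugate $P'$ of $P$ and some generic torsion character $L_x$, $x\in\Gamma_\qq$, the sheaf $Q_{P',L_x}$ has a non-unitary constituent. We may assume $P'=P$. By Lemma \ref{iso}, all its non-negligible constituents are non-unitary. Lemma \ref{pos} and the openness of injectivity give $K(x+\rr w)\cap\pi_P\sH=0$. By Lemma \ref{hull}, $K(x+\rr e)\cap\pi_P\sH=0$.

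Choose $M_0$ so that the maximal abelian subfield of $\Phi$ lies in the $M_0$-th cyclotomic field. Then $N_{\pi_P}(b)\neq0$ for every conjugate $b$ of $a_k$. This contradicts Lemma \ref{det} and Corollary \ref{vanish}.

Hence, for large $k$, the constituents of $Q_{P,\chi_k}$ are unitary together with all their Galois conjugates. They lie in $R^1f_*L_{\chi_k}$, which is defined over a ring of cyclotomic integers. So they have finite monodromy.

{\it Step 2: passing to a product.} These constituents have bounded rank, and are local systems on a fixed open set $B^\circ\subset\cc^*$ over which $f$ is a smooth fibration. By Jordan's theorem their monodromy groups have abelian subgroups of bounded index. The group $\pi_1(B^\circ)$ has finitely many subgroups of given index. So on one finite \'etale cover $C_1\to B^\circ$, independent of $k$, they all become sums of torsion characters. We may assume that each component of $U\times_{\cc^*}C_1$ has connected fibers over $C_1$.

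By generic vanishing, $V_P(\chi_k)$ is the sum of the groups $IH^1$ of these constituents, with their multiplicities. Pull back a nonzero element of $N(U,\chi_k)\cap V_P(\chi_k)$. For some component $f':U'\to C_1$ and some torsion character $\eta_k$ of $C_1$, it has a nonzero projection to
\begin{equation}\label{piece}
IH^1(C_1,\eta_k)\otimes H^0\big(C_1,R^1f'_*L_{\chi_k}\otimes L_{\eta_k}^{-1}\big).
\end{equation}
We may take $U'$ independent of $k$. Let $C_2$ be a fiber of $f'$. By the theorem of the fixed part, the second factor of \eqref{piece} embeds in $IH^1(C_2,\chi_k)$. On suitable finite covers, all these maps are complex linear combinations of morphisms of rational Hodge structures \cite{z}. By the Lefschetz theorem on $(1,1)$-classes, the space
\begin{equation}\label{tensor}
IH^1(C_1,\eta_k)\otimes IH^1(C_2,\chi_k)
\end{equation}
contains a nonzero linear combination of divisor classes.

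{\it Step 3: the characters $\eta_k$.} Let $q_2:\Gamma\to\sO(C_2)^*/\cc^*$ be the restriction, so that $q_2(w)=0$. We claim that, along a subsequence, $L_{\eta_k}=L_\theta\otimes L_{q_1a_k}$. Here $\theta$ is a fixed torsion character, and $q_1:\Gamma\to(\sO(C_1)^*/\cc^*)\otimes\qq$ is a fixed homomorphism with $q_1(w)\neq0$.

If $q_2=0$, the units $t^m$ come from $C_1$, and this defines $q_1$. Then $L_{\eta_k}\otimes L_{q_1a_k}^{-1}$ is one of the finitely many characters occurring in $R^1f'_*\cc$, which proves the claim.

Suppose $q_2\neq0$. Since \eqref{piece} is nonzero and $C_1$ is affine, the character $\chi_k\cdot f'^*\eta_k^{-1}$ of $U'$ has nonzero $H^1$. The restrictions of these characters to $C_2$ take infinitely many values. By \cite{a,bw}, the characters of $U'$ with nonzero $H^1$ form a finite union of torsion cosets, and each one of positive dimension is a translate of $g^*\mb(C)$ for a morphism $g$ from $U'$ onto a curve $C$. So we may assume that all our characters lie in one such translate, with $g$ nonconstant on $C_2$.

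The map $(f',g)$ is dominant. Hence
$$H^1(C_1,\qq)\oplus H^1(C,\qq)\to H^1(U',\qq)$$
is an injective morphism of mixed Hodge structures. The $\chi_k$ are Zariski dense in the character torus of $T$, so its image contains the classes $(2\pi i)^{-1}d\log t^m$. By strictness, the two components of such a class are rational classes of type $(1,1)$. They are therefore rational multiples of classes of units. Let $q_1(m)$ be the first component. In particular $q_1(w)$ is the class of $f$, which is nonzero.

The pullback of $L_{\eta_k}\otimes L_{q_1a_k}^{-1}$ to $U'$ now lies in a fixed translate of $g^*\mb(C)$. By the same injectivity, only finitely many characters of $C_1$ have this property. The claim follows.

Finally, replace $C_1$ by a finite cover on which $\theta$ is trivial and $q_1$ is integral. Then \eqref{tensor} contradicts Proposition \ref{prod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
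Finitely many points of $T$ support a constituent of $M$. Let $B'$ be the union of the curves in $U$ lying over them. By \eqref{split}, Proposition \ref{punct} and Laurent's theorem, $N(U,\chi)$ restricts to zero on $U-B'$ for all torsion $\chi$ outside finitely many proper torsion cosets. Divisors on a cover of $S$ extend to the corresponding cover of $U$, so $N(U,\chi)$ maps onto $N(S,\chi)$. Thus $N(S,\chi)$ restricts to zero on $S-B$, where $B=B'\cap S$. Conversely, every class of degree two supported on $B$ is a combination of divisor classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z'\subset Z$ be a torsion coset of positive dimension. We show that $\rho$ is constant on its torsion points outside finitely many smaller torsion cosets. The theorem then follows by induction on the dimension and inclusion--exclusion.

Write $Z'=\theta Z^0$, where $\theta$ is torsion and $Z^0$ is the torus attached to independent units $t_1,\dots,t_r$. If $U$ is a curve, it is affine and $\rho=0$. Otherwise let $S\subset U$ be a general linear section of dimension two. By the Lefschetz theorem \cite{gm}, $\pi_1(S)=\pi_1(U)$, and restriction is injective on $H^2$ for every finite cover. By strictness and the theorem on $(1,1)$-classes, $N(U,\chi)$ is the preimage of $N(S,\chi)$.

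Apply Theorem \ref{surf} to the cover of $S$ that kills $\theta$, and let $B\subset S$ be the image of the resulting curves. For all torsion $\chi\in Z'$ outside finitely many smaller torsion cosets, we obtain
$$\rho(\chi)=\dim\ker\big(H^2(U,L_\chi)\to H^2(S-B,L_\chi)\big).$$
The map on the right comes from a morphism of finite complexes of free modules over $\sO(Z')$. So the dimension of its kernel is constant on a dense Zariski open subset of $Z'$. By Laurent's theorem, the torsion points of the complement lie in finitely many smaller torsion cosets.
\end{proof}

\end{document}
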